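# Jack measures with rough symbols, and edge universality for all β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moll proved limit shapes and Gaussian fluctuations for the Jack measures $M(v,v)$ under two restrictions: the symbol $v$ is real-analytic, and the partition is observed at the macroscopic scale. We go beyond both. At fixed Jack parameter, for symbols with summable Fourier coefficients, the central limit theorem holds if and only if $v\in H^{1/2}$. At high and low temperature, limit shapes and Gaussian fluctuations hold for every $v\in L^2$. At fixed Jack parameter we also find the microscopic limit of the longest rows. For every $\beta>0$, a unique nondegenerate maximum of $v$ gives the Airy$_\beta$ process. Degenerate maxima give universal multicritical processes, and several maxima of equal order give independent superpositions.

## 1. Introduction

### 1.1 Setting

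Fix $\varepsilon_2<0<\varepsilon_1$ and put
$$h=\sqrt{-\varepsilon_1\varepsilon_2},\qquad \bar\varepsilon=\varepsilon_1+\varepsilon_2,\qquad \alpha=\varepsilon_1/|\varepsilon_2|,\qquad \beta=2/\alpha .$$
Moll's $\hbar$ is $h^2$. A *symbol* is a real function $v(\theta)=\sum_{k\ge1}(V_ke^{-ik\theta}+\overline{V_k}e^{ik\theta})$ in $L^2(\mathbb T)$. Integrals over $\mathbb T$ are normalized, and $H^s$ denotes a Sobolev space. With $P_\lambda$ the Jack functions of [Mac, VI.10], the Jack measure $M(v,v)$ is
$$\mathbb P_v(\lambda)=\exp\Big(-\frac1{h^2}\sum_k\frac{|V_k|^2}{k}\Big)\,\frac{\big|P_\lambda(p_k=V_k/|\varepsilon_2|)\big|^2}{\langle P_\lambda,P_\lambda\rangle_\alpha}.$$

Put $x_i=\varepsilon_1\lambda_i+\varepsilon_2(i-1)$ and $\Sigma_\lambda=\bigcup_{i\ge1}[x_i+\varepsilon_2,x_i]$. The *profile* $\omega_\lambda(c)$ has slope $-1$ on $\Sigma_\lambda$ and slope $+1$ elsewhere, and equals $|c|$ for large $|c|$. The *transition measure* $\tau_\lambda$ [Ke] is defined, for any $n$ with $\lambda_{n+1}=0$, by
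$$G_\lambda(z)=\int\frac{\tau_\lambda(dc)}{z-c}=\frac1{z-x_{n+1}}\prod_{i\le n}\Big(1+\frac{|\varepsilon_2|}{z-x_i}\Big).\tag{1}$$
It is a probability measure with mean $0$ and variance $h^2|\lambda|$. For $\operatorname{Im}z>0$, (1) gives
$$-\arg G_\lambda(z)=\int\frac{1-\omega_\lambda'(c)}2\,\mathsf P_z(c)\,dc,\qquad \mathsf P_z(c)=\frac{\operatorname{Im}z}{|z-c|^2}.\tag{2}$$
Moll's statistics $O_\ell=\frac12\int c^\ell\omega_\lambda''$ are universal polynomials in the moments $m_1,\dots,m_\ell$ of $\tau_\lambda$. For example, $O_2=2h^2|\lambda|$.

Identify $\ell^2=\ell^2(\mathbb Z_{\ge0})$ with the Hardy space through $e_j=e^{ij\theta}$. Let $De_j=je_j$ and $Se_j=e_{j+1}$, and let $T_u$ be the Toeplitz operator with symbol $u$. Put
$$L=\bar\varepsilon D+T_v .$$
This operator is essentially self-adjoint on the span of the $e_j$ if $v$ is bounded. The same holds for any $v\in L^2$ if $\bar\varepsilon\ne0$, because $\|T_vf\|\le\|v\|_2\|f\|_\infty$ makes $T_v$ infinitesimally $D$-bounded.

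Replacing $\tau_\lambda$ by the spectral measure of $L$ at $e_0$ defines $\mathbf G,\boldsymbol\omega,\mathbf m_\ell,\mathbf O_\ell$. The profile $\boldsymbol\omega$ is Moll's limit shape. At $\bar\varepsilon=0$, Szegő's theorem gives $\mathbf O_\ell=\int_{\mathbb T}v^\ell$ for bounded $v$ [M, §2.3]. We write $\nabla$ for the $L^2$-gradient in $v$, defined modulo constants, and
$$(u,u')_{1/2}=\operatorname{Re}\sum_{k\ge1}k\,\hat u(k)\overline{\hat u'(k)}.$$

### 1.2 Previous results

Moll [M, Problem 1.3.3] asks for the behaviour of $\omega_\lambda$ as $h\to0$, for $v\in L^2$. His main theorems assume $|V_k|\le Ar^k$ with $r<1$. They give a law of large numbers and a central limit theorem for the $O_\ell$, with either $\alpha$ or $\bar\varepsilon$ fixed.

Huang [H] and Cuenca–Dołęga–Moll [CDM] prove global theorems for other Jack measures, in which one specialization is principal or Plancherel. The paper [CDM] includes uniform convergence of profiles, and a law of large numbers for the first rows of the Jack–Plancherel measure at low temperature.

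At the edge, the following is known.

- Guionnet and Huang [GH] prove Airy$_\beta$ limits for discrete $\beta$-ensembles and for the Jack–Plancherel measure, for $\beta\ge1$. Dimitrov, Gao, Gu and Niedernhofer [DGGN] apply this to a class of Jack measures with homogeneous specializations.
- Xu [X] proves convergence of edge moments for a class of Jack processes with nonnegative power sums, and identifies the limit with Airy$_\beta$ for $\beta\ge1$.
- Huang, Xu and Xu [HXX] obtain the Airy$_\beta$ line ensemble for all $\beta>0$ from Markov chains with jumps $0$ or $1$. This includes Jack processes with dual specializations, but not Plancherel ones.
- For $\beta=2$ the measure is determinantal. Multicritical edges are treated in [BBW, KZ], and split Fermi seas in [W].

For $\beta\neq2$, none of these edge results covers $M(v,v)$ with general $v$.

### 1.3 New results

**Theorem 1 (global asymptotics).** Let $\lambda\sim\mathbb P_v$ and $h\to0$.

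**(a)** Suppose $\bar\varepsilon\to\bar\varepsilon_0\in\mathbb R$. Assume either that $v\in L^2$ and $\bar\varepsilon_0\ne0$, or that $v\in L^\infty$. Then $\|\omega_\lambda-\boldsymbol\omega\|_\infty\to0$ in probability, where $\boldsymbol\omega$ is taken at $\bar\varepsilon_0$.

**(b)** Fix $\alpha$ and suppose $\sum|V_k|<\infty$. If $v\in H^{1/2}$, the variables $h^{-1}(O_\ell-\int_{\mathbb T}v^\ell)$, $\ell\ge2$, converge jointly to Gaussians with means and covariances
$$(\alpha^{1/2}-\alpha^{-1/2})\,\partial_{\bar\varepsilon}\mathbf O_\ell\big|_{\bar\varepsilon=0},\qquad \ell\ell'\,(v^{\ell-1},v^{\ell'-1})_{1/2}.$$
If $v\notin H^{1/2}$, no centering makes $O_2/h$ tight.

**(c)** Fix $\bar\varepsilon$ and $n\ge2$, and let $v\in H^{n-3/2}$. The variables $h^{-1}(O_\ell-\mathbf O_\ell)$, $2\le\ell\le n$, converge jointly to centered Gaussians with covariances $(\nabla\mathbf O_\ell,\nabla\mathbf O_{\ell'})_{1/2}$.

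**(d)** Fix $\bar\varepsilon<0$ and let $v\in L^2$. Let $\mu_1>\mu_2>\cdots$ be the eigenvalues of $L$, with normalized eigenfunctions $\phi_i$. The variables $h^{-1}(x_i-\mu_i)$, $i\ge1$, converge jointly to centered Gaussians with covariances $(|\phi_i|^2,|\phi_j|^2)_{1/2}$.

In (b), the derivative is defined by the chain rule and $\partial_{\bar\varepsilon}\mathbf m_\ell=\sum_{i+j=\ell-1}\langle D^{1/2}T_v^ie_0,D^{1/2}T_v^je_0\rangle$. Parts (b) and (c) contain Moll's limit theorems.

By Jack duality [Mac, VI.10], transposing $\lambda$ corresponds to $(\varepsilon_1,\varepsilon_2,v)\mapsto(-\varepsilon_2,-\varepsilon_1,-v)$. So every statement about rows has a counterpart for columns. In particular, (d) describes the columns when $\bar\varepsilon>0$.

For the edge, fix an integer $p\ge1$ and consider the following hypothesis.

**(H)** $v\in H^s$ for some $s>2p+\frac12$. The maximum $E$ of $v$ is attained exactly at $\theta_1,\dots,\theta_m$, and $v(\theta_j+\xi)=E-\kappa_j\xi^{2p}+o(\xi^{2p})$ with $\kappa_j>0$.

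**Theorem 2 (edge universality).** For every $\beta>0$ and $p\ge1$ there is a random real sequence $\mathcal A^{\beta,p}=(\mathcal A_1\ge\mathcal A_2\ge\cdots)$, tending to $-\infty$, with the following property. If $v$ satisfies (H), $\alpha=2/\beta$ is fixed and $h\to0$, then
$$\Big(\frac{\varepsilon_1\lambda_i-E}{|\varepsilon_2|^{2p/(2p+1)}}\Big)_{i\ge1}$$
converges in finite-dimensional distributions to the decreasing rearrangement of
$$\bigcup_{j=1}^m\kappa_j^{1/(2p+1)}\mathcal A^{(j)},$$
where the $\mathcal A^{(j)}$ are independent copies of $\mathcal A^{\beta,p}$. Moreover, $\mathcal A^{\beta,1}$ is the Airy$_\beta$ process of [RRV].

The case $m=p=1$ is open and dense in $H^s$ for $s>5/2$. Thus the first row of a generic $M(v,v)$ has Tracy–Widom$_\beta$ fluctuations, with no positivity assumption on the complex numbers $V_k$.

For example, $v=2\cos\theta$ gives the Poissonized Jack–Plancherel measure of mean size $n=h^{-2}$. For every $\beta>0$, the variables $\alpha^{5/6}n^{-1/6}(\lambda_i-2\sqrt{n/\alpha})$ converge to Airy$_\beta$.

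We do not treat maxima of different orders, unbounded $v$ at fixed $\alpha$, or two distinct specializations.

**Method and credit.** Following Moll, we evaluate the Nazarov–Sklyanin operator [NS] in a coherent state. We view it as a single graded operator, as in [MM]. A Weyl displacement, as in Hepp's classical limit [Hep], turns it into a perturbation of $T_v$.

Edge Laplace transforms go back to [So, O], and Xu [X] first used Nazarov–Sklyanin operators at the edge. Our Wick sums are an operator form of the paths in [M, X]. The main difference is that we never expand $T_v$ into paths. We control it by Wiener–Hopf factorization and Combes–Thomas weights, which are insensitive to the signs of the $V_k$.

## 2. The operator framework

Let $\mathcal F$ be the completion of the symmetric functions for $\langle\cdot,\cdot\rangle_\alpha$, with vacuum $\Omega=1$. Let $\mathsf a_k^*$ be multiplication by $\alpha^{-1/2}p_k$, so that $[\mathsf a_k,\mathsf a_l^*]=k\mathbf 1_{k=l}$. These operators identify the spaces $\mathcal F$ for different $\alpha$. The degree operator is $\mathcal N=\sum\mathsf a_k^*\mathsf a_k$.

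On $\mathcal H=\mathcal F\otimes\ell^2$ put
$$M=\mathcal N+D,\qquad J=\sum_{k\ge1}(\mathsf a_kS^k+\mathsf a_k^*S^{*k}),\qquad \mathcal L=hJ+\bar\varepsilon D .$$
The operator $\mathcal L$ preserves the finite-dimensional eigenspaces of the total degree $M$, and is self-adjoint as a direct sum. Write $\iota_f\Psi=\Psi\otimes f$ and $\iota=\iota_{e_0}$.

The Nazarov–Sklyanin theorem [NS, Theorem 2], in the normalization of [M, §4.3], states that
$$\iota^*\mathcal L^n\iota\,P_\lambda=m_n(\lambda)P_\lambda\qquad\text{for all }n,\lambda.\tag{3}$$

Let $W_v=\exp\big(h^{-1}\sum_k(\overline{V_k}\mathsf a_k^*-V_k\mathsf a_k)/k\big)$ be the Weyl unitary. Then $\mathbb P_v(\lambda)=|\langle P_\lambda,W_v\Omega\rangle|^2/\|P_\lambda\|^2$. Let a function $F(\lambda)$ act diagonally on the $P_\lambda$, and put $\widehat F=W_v^*FW_v$. The map $F\mapsto\widehat F$ is multiplicative, and $\mathbb E_vF=\langle\Omega,\widehat F\Omega\rangle$ whenever $\Omega\in\operatorname{Dom}\widehat F$.

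**Lemma 1.** (i) The total variation distance satisfies $d_{TV}(\mathbb P_v,\mathbb P_{v'})^2\le h^{-2}\sum_k|V_k-V_k'|^2/k$.

(ii) Suppose the $V_k$ decay exponentially. Put $\mathcal L_v=\mathcal L+T_v$ and $F(\lambda)=\int g\,d\tau_\lambda$. Then $\widehat F\Psi=\iota^*g(\mathcal L_v)\iota\Psi$ whenever $\iota\Psi\in\operatorname{Dom}g(\mathcal L_v)$.

*Proof.* (i) The distance is at most the trace distance $(1-|\langle W_v\Omega,W_{v'}\Omega\rangle|^2)^{1/2}$. The squared overlap is $\exp(-h^{-2}\sum|V_k-V'_k|^2/k)$.

(ii) By polynomial interpolation in each degree, (3) gives $\iota^*g(\mathcal L)\iota P_\lambda=F(\lambda)P_\lambda$. The unitary $W_v$ preserves the core $\bigcap_n\operatorname{Dom}M^n$, and $W_v^*\mathsf a_kW_v=\mathsf a_k+\overline{V_k}/h$. Hence $W_v^*\mathcal LW_v=\mathcal L_v$. Conjugating by $W_v$ proves the claim. ∎

We will always use (i) to replace $v$ by a Fourier truncation before using (ii).

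**Lemma 2.** We have $\|J\Xi\|\le2\|M\Xi\|$, also when the sum defining $J$ is restricted to any set of $k$. Moreover,
$$\|J(\Psi\otimes f)\|\le2\|f\|_{\ell^1}\|\mathcal N^{1/2}\Psi\|+\|Df\|\,\|\Psi\|.\tag{4}$$

*Proof.* Write $J=J_-+J_-^*$ with $J_-=\sum\mathsf a_kS^k$. For $\Xi=\sum_j\Xi_j\otimes e_j$ and $\Xi'$ of degree $n$,
$$|\langle\Xi',J_-\Xi\rangle|\le\sum_{j,k}\|\Xi'_{j+k}\|\,\|\mathsf a_k\Xi_j\|\le\|\Xi'\|\sum_{j\le n}\sqrt{n-j}\,\|\Xi_j\|\le n\|\Xi'\|\|\Xi\|.$$
This proves the first claim.

For (4), first note that $\|J_-(\Psi\otimes e_j)\|=\|\mathcal N^{1/2}\Psi\|$. Next, the commutation relations give
$$\|J_-^*(\Psi\otimes f)\|^2=\|\Psi\|^2\sum_kk\|S^{*k}f\|^2+\sum_{k,l}\langle\mathsf a_l\Psi,\mathsf a_k\Psi\rangle\langle S^{*k}f,S^{*l}f\rangle .$$
The first term is at most $\|\Psi\|^2\|Df\|^2$. The matrix $|\langle S^{*k}f,S^{*l}f\rangle|$ has row sums at most $\|f\|_{\ell^1}^2$. By Schur's test, the second term is at most $\|f\|_{\ell^1}^2\|\mathcal N^{1/2}\Psi\|^2$. ∎

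For $u\in H^{1/2}$ put $\Phi(u)=\sum_{k\ge1}(\hat u(-k)\mathsf a_k+\hat u(k)\mathsf a_k^*)$. For $\Psi$ of finite degree, $\Phi(u)\Psi$ is continuous in $u\in H^{1/2}$. Directly from the definition of $J$,
$$\iota_{f'}^*J\iota_f=\Phi(\overline{f'}f).\tag{5}$$

**Lemma 3.** Let $X_{i,h}$ be finitely many real functions of $\lambda$. Suppose that $\widehat X_{i,h}\Psi\to(\Phi(u_i)+c_i)\Psi$ for every $\Psi$ of finite degree, with $u_i\in H^{1/2}$ and $c_i$ real. Then the $X_{i,h}$ converge jointly to Gaussians with means $c_i$ and covariances $(u_i,u_j)_{1/2}$.

*Proof.* By taking linear combinations it suffices to treat one variable. The field operator $\Phi(u)$ is essentially self-adjoint on vectors of finite degree, and its spectral measure at $\Omega$ is $N(0,(u,u)_{1/2})$. Convergence on a core of the limit implies strong resolvent convergence [RS, §VIII.7]. Hence the characteristic functions $\langle\Omega,e^{it\widehat X_h}\Omega\rangle$ converge. ∎

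## 3. Proof of Theorem 1

Throughout this section, $\Psi$ is a fixed vector of finite degree and $v_h$ is a Fourier truncation of $v$.

### Part (a)

Choose $v_h$ with $\|v-v_h\|_2=o(h)$. Then $\mathcal L_{v_h}\to1\otimes L$ on vectors of finite degree, which form a core of $1\otimes L$. So for nonreal $z$,
$$(z-\mathcal L_{v_h})^{-1}\to1\otimes(z-L)^{-1}\quad\text{strongly}.\tag{6}$$
By Lemma 1, $G_\lambda(z)\to\mathbf G(z)$ in probability.

The area $\int(\omega_\lambda-|c|)\,dc=2h^2|\lambda|$ has mean at most $2\sum|V_k|^2$. The 1-Lipschitz functions $\omega\ge|c|$ of area at most $C$ satisfy $\omega-|c|\le C/|c|$, so they form a compact set for the uniform distance. On this set the integrals in (2) are continuous, and countably many of them determine $\omega$. This proves (a).

### Part (b)

Here $\bar\varepsilon=Qh$ with $Q=\alpha^{1/2}-\alpha^{-1/2}$. Suppose $v\in H^{1/2}$, and truncate to $k\le1/h$. By Lemma 1(i), the squared total variation cost is at most $\sum_{k>1/h}k|V_k|^2\to0$.

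The functions in $H^{1/2}$ with summable Fourier coefficients form a Banach algebra, on which the Szegő projection is bounded. Hence $f_j:=T_{v_h}^je_0\to T_v^je_0$ in this algebra. Since $f_j$ has degree at most $j/h$, for any $R$ we have
$$h\|Df_j\|^2\le hR\,\|D^{1/2}f_j\|^2+j\sum_{k>R}k|\hat f_j(k)|^2 .$$
Letting $h\to0$ and then $R\to\infty$ gives $h\|Df_j\|=o(h^{1/2})$.

Expand $\widehat m_\ell\Psi=\iota^*(T_{v_h}+\mathcal L)^\ell\iota\Psi$ into words. All intermediate vectors have degree at most $C/h$, and on such vectors $\mathcal L$ is bounded uniformly in $h$.

A word with at least two letters $\mathcal L$ has the form $\iota_{f_i}^*\mathcal L\,Y\mathcal L\,\iota_{f_j}\Psi$, where $Y$ is a shorter word. By (4), $\|\mathcal L\iota_{f_j}\Psi\|=o(h^{1/2})$. Again by (4), $\|\mathcal L\iota_{f_i}\Psi'\|=O(h^{1/2})$ uniformly over unit vectors $\Psi'$ of degree at most $C/h$. Pairing with such $\Psi'$ shows that the word has norm $o(h)$.

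By (5), therefore,
$$\widehat m_\ell\Psi=\langle e_0,f_\ell\rangle\Psi+h\sum_{i+j=\ell-1}\big(\Phi(\overline{f_i}f_j)+Q\langle f_i,Df_j\rangle\big)\Psi+o(h).$$
Telescoping gives
$$\mathbf m_\ell-\langle e_0,f_\ell\rangle=\sum_{i+j=\ell-1}\int_{\mathbb T}(v-v_h)\,\overline{T_v^ie_0}\,f_j=O(\|v-v_h\|_{H^{-1/2}})=o(h).$$
Hence
$$h^{-1}(\widehat m_\ell-\mathbf m_\ell)\Psi\to\big(\Phi(\nabla\mathbf m_\ell)+Q\,\partial_{\bar\varepsilon}\mathbf m_\ell\big)\Psi.$$
Lemma 3 and the delta method give the central limit theorem, since $\nabla\mathbf O_\ell=\ell v^{\ell-1}$.

For the converse, the Cauchy identity gives
$$\big|\mathbb E_ve^{ith|\lambda|}\big|=\exp\Big(-\sum_k|V_k|^2\,\frac{1-\cos(thk)}{kh^2}\Big).$$
If $\sum k|V_k|^2=\infty$, Fatou's lemma shows that this tends to $0$ for every $t\ne0$. This excludes tightness of $O_2/h=2h|\lambda|$ under any centering.

### Part (c)

Choose $v_h$ with $\|v-v_h\|_{H^{n-3/2}}=o(h)$. Let $\mathcal H^s=\operatorname{Dom}(1+M)^s$. The homogeneous components of a vector $\Xi$ satisfy
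$$\|(T_v\Xi)^{(d)}\|\le\sum_k|\hat v(k)|\,\|\Xi^{(d-k)}\|.$$
So for $s>1/2$, the norm of $T_v$ on $\mathcal H^s$ is at most $C_s\|v\|_{H^s}$.

Read the product $\iota^*\mathcal L_v^\ell\iota\Psi$ from right to left.

- The first factor gives $\Psi\otimes T_ve_0+hJ\iota\Psi\in\mathcal H^{\ell-3/2}$.
- Each of the next $\ell-2$ factors maps $\mathcal H^s$ to $\mathcal H^{s-1}$, for some $s\ge3/2$.
- The last factor, $\iota^*\mathcal L_v=\iota^*_{T_ve_0}+h\iota^*J$, maps $\mathcal H^{1/2}$ to $\mathcal F$. This follows from (4) with $f=e_0$, because $J\iota$ preserves degree.

Each factor is affine in $(v,h)\in H^{n-3/2}\times\mathbb R$, with bounded coefficients. Expanding in $h$ and using (5) gives
$$\widehat m_\ell\Psi=\mathbf m_\ell\Psi+h\Phi(\nabla\mathbf m_\ell)\Psi+o(h),\qquad \nabla\mathbf m_\ell=\sum_{i+j=\ell-1}\overline{L^ie_0}\,L^je_0\in H^{1/2}.$$
Lemma 3 and the delta method finish the proof.

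### Part (d)

Gérard and Kappeler [GK, §§2–3] prove the following for $v\in L^2$; their Lax operator is $L/\bar\varepsilon$. The spectrum of $L$ is discrete and simple, $\mu_{i+1}\le\mu_i+\bar\varepsilon$, and
$$\mathbf G(z)=\frac1{z-\mu_1}\prod_{i\ge1}\frac{z-\mu_i-\bar\varepsilon}{z-\mu_{i+1}}.$$
So $\boldsymbol\omega$ has slope $-1$ on $\boldsymbol\Sigma=\bigcup_i[\mu_i+\bar\varepsilon,\mu_i]$, and slope $+1$ elsewhere. Note also that $\varepsilon_2=\bar\varepsilon+O(h^2)$.

By (a), the function $|\Sigma_\lambda\cap[c,\infty)|=(\omega_\lambda(c)-c)/2$ converges uniformly in probability. It equals $(i-\frac12)|\varepsilon_2|$ at $c=x_i+\varepsilon_2/2$. Its limit takes the corresponding value at $\mu_i+\bar\varepsilon/2$ and is strictly decreasing there. Hence $x_i\to\mu_i$ in probability.

Fix $j$. Choose a real $\varphi\in C_c^\infty$ equal to $0$ on $(-\infty,\mu_j+\frac23\bar\varepsilon]$ and to $1$ on $[\mu_j+\frac13\bar\varepsilon,\mu_1+1]$. With probability tending to one,
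$$\int_{\Sigma_\lambda}\varphi-\int_{\boldsymbol\Sigma}\varphi=x_j-\mu_j+O(h^2).\tag{7}$$

Take a compactly supported almost analytic extension $\tilde\varphi$ of $\varphi$, symmetric under conjugation, with $|\bar\partial\tilde\varphi|\le C\eta^6$, where $\eta=|\operatorname{Im}z|$. By (2) and the Helffer–Sjöstrand formula,
$$\int_{\Sigma_\lambda}\varphi=-\frac1\pi\int_{\mathbb C}\bar\partial\tilde\varphi\,\log G_\lambda\;d^2z,\tag{8}$$
and the same holds for $\boldsymbol\Sigma$ and $\mathbf G$.

Work under $\mathbb P_{v_h}$, with $v_h$ as in (a). Put $f_z=(z-L)^{-1}e_0$. On the support of $\tilde\varphi$ we have $\|(1+D)f_z\|\le C/\eta$. The resolvent identity gives
$$h^{-1}\big(\widehat G_\lambda(z)-\mathbf G(z)\big)\Psi=\iota^*(z-\mathcal L_{v_h})^{-1}\big(J+h^{-1}T_{v_h-v}\big)(\Psi\otimes f_z).$$
This vector has norm at most $C\eta^{-2}$. By (5) and (6), it converges to $\Phi(\overline{f_{\bar z}}f_z)\Psi=\Phi(\nabla\mathbf G(z))\Psi$.

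Jensen's inequality gives $|\operatorname{Im}G_\lambda|\ge\eta/(|z|^2+h^2|\lambda|)$, and similarly for $\mathbf G$. So on the event $h^2|\lambda|\le R$,
$$\big|\log G_\lambda-\log\mathbf G-(G_\lambda-\mathbf G)/\mathbf G\big|\le C_R\,\eta^{-2}|G_\lambda-\mathbf G|^2 .$$
The right side has mean $O(h^2\eta^{-6})$. Since $h^2|\lambda|$ is tight, linearizing the logarithm in (8) costs $O_P(h^2)$.

By dominated convergence, the linearized statistic divided by $h$ satisfies the hypothesis of Lemma 3, with mean zero and
$$u_j=-\frac1\pi\int\bar\partial\tilde\varphi\,\frac{\nabla\mathbf G}{\mathbf G}\,d^2z=\nabla\int_{\boldsymbol\Sigma}\varphi=\nabla\mu_j=|\phi_j|^2 .$$
The last equality is first-order perturbation theory. Together with (7), this proves (d). ∎

## 4. A scaling limit for the operator at the edge

Fix $\alpha$ and $p$. Then $\mathcal L=|\varepsilon_2|B$, where
$$B=\sqrt\alpha\,J+(\alpha-1)D,\qquad \|B\Xi\|\le c_0\|M\Xi\|,\qquad c_0=2\sqrt\alpha+|\alpha-1|\ge1 .$$
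Put $t_0=1/(4c_0)$. From now on $\delta\to0$ along a sequence, and constants do not depend on $\delta$.

### 4.1 Admissible families

Fix distinct points $\theta_1,\dots,\theta_m$ and numbers $\kappa_j>0$. Put $d(\theta)=\operatorname{dist}(\theta,\{\theta_j\})/\delta$.

For each $\delta$, let $a$ be a nonnegative function on $\mathbb T$ that is analytic near the strip $|\operatorname{Im}\theta|\le\delta$. Let $r=r_\delta\in[0,1)$ satisfy $\delta/(1-r)\to0$. We require $r=0$ unless $m=1$ and $\theta_1=0$; the case $r\neq0$ is needed only in §5.3. Put
$$\mathsf k(\theta)=\frac{1-r}{1-re^{i\theta}}.$$

The family is *admissible* if, for some $C_1\ge1$ and all real $\theta,\xi$:

- **(A1)** $|a(\theta+iy)-a(\theta)|\le\frac12a(\theta)+C_1$ for $|y|\le\delta$;
- **(A2)** $1+a(\theta+\delta\xi)\le C_1(1+|\xi|)^{2p}(1+a(\theta))$;
- **(A3)** $a(\theta_j+\delta\xi)\to\kappa_j\xi^{2p}$ for each $j$;
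- **(A4)** $|\mathsf k|^2/(\zeta+a)\le C_1/(\zeta+d^2)$ on $\mathbb T$, for all $\zeta\ge1$.

**Main example.** Let $v$ satisfy (H), and let $v_\delta$ be its truncation to $k\le1/\delta$. Put
$$E_\delta=\max v_\delta,\qquad a=\delta^{-2p}(E_\delta-v_\delta),\qquad r=0 .$$
By (H), $\sum k^{2p}|V_k|<\infty$. Hence $\|(v-v_\delta)^{(n)}\|_\infty=o(\delta^{2p-n})$ for $n\le2p$. It follows that
$$E_\delta=E+o(\delta^{2p}),\qquad a=\delta^{-2p}(E-v)+o(1),\qquad 1+a\asymp(1+d)^{2p}.\tag{9}$$
This gives (A2)–(A4).

Further, $\delta^n|a^{(n)}|\le C(1+d)^{2p-n}$ on $\mathbb T$ for $1\le n<2p$, and $\delta^{2p}|a^{(2p)}|\le C$ in the strip. By Taylor's formula, the left side of (A1) is at most $C(1+d)^{2p-1}$. So (A1) holds as well.

### 4.2 Uniform estimates

Fix an admissible family and let $A=T_a$. For $\zeta\ge1$, let $\psi_\zeta$ be the outer function with $|\psi_\zeta|^2=(\zeta+a)^{-1}$ whose value at $e^{i\theta}=r$ is positive. This value is $g_\zeta^{1/2}$, where
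$$g_\zeta=\exp\Big(-\int_{\mathbb T}\pi_r\log(\zeta+a)\Big)\le g_1,$$
and $\pi_r=\frac{1+r}{1-r}|\mathsf k|^2$ is the Poisson kernel of the disc. Define
$$b=(\delta g_1)^{-1/2}\,\mathsf k .$$
We have $\zeta+A=T_{1/\psi_\zeta}^*T_{1/\psi_\zeta}$, and $\mathsf k$ is a multiple of the reproducing kernel at $r$. Therefore
$$(\zeta+A)^{-1}=T_{\psi_\zeta}T_{\psi_\zeta}^*,\qquad(\zeta+A)^{-1}b=\Big(\frac{g_\zeta}{\delta g_1}\Big)^{1/2}\psi_\zeta\,\mathsf k .\tag{10}$$

For $0\le\sigma\le1$ put $\|\Xi\|_{(\sigma)}=\|e^{\sigma\delta M}\Xi\|$. On $\mathcal F$ and $\ell^2$, use $\mathcal N$ and $D$ in place of $M$. We write $\|\cdot\|_{\sigma'\to\sigma}$ for the associated operator norms.

**Lemma 4.** For $0<s\le1$,
$$\|e^{-sA}\|_{\sigma\to\sigma}\le e^{2C_1s},\qquad \|e^{-sA}b\|_{(1)}\le Cs^{-3/4}.$$

*Proof.* Conjugating $A$ by $e^{\sigma\delta D}$ gives the Toeplitz operator with symbol $a(\theta-i\sigma\delta)$. For complex $z$ with $|z-s|\le s/4$, (A1) gives
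$$\operatorname{Re}\big(z\,a(\theta-i\sigma\delta)\big)\ge\tfrac34s\,a(\theta)-\tfrac54s\big(\tfrac12a(\theta)+C_1\big)\ge-2C_1s .$$
Hence $\|e^{-zA}\|_{\sigma\to\sigma}\le e^{2C_1s}$. This proves the first bound. By Cauchy's estimate, it also gives $\|Ae^{-sA}\|_{\sigma\to\sigma}\le C/s$.

Let $\zeta=2C_1/s$. By (A1), $\operatorname{Re}(\zeta+a(\theta+iy))\ge\frac12(\zeta+a(\theta))$ in the strip. So $\psi_\zeta$ continues analytically across the strip by reflection:
$$\psi_\zeta(\theta-i\delta)^{-1}=\big(\zeta+a(\theta-i\delta)\big)\,\overline{\psi_\zeta(\theta+i\delta)}.$$
By the Poisson formula and (A2),
$$-2\log|\psi_\zeta(\theta+i\delta)|=\int_{\mathbb R}\frac{\log(\zeta+a(\theta+\delta\xi))}{\pi(1+\xi^2)}\,d\xi\le\log(\zeta+a(\theta))+C .$$
Thus $|\psi_\zeta(\theta-i\delta)|^2\le C/(\zeta+a(\theta))$. Also $|\mathsf k(\theta-i\delta)|\le2|\mathsf k(\theta)|$ for small $\delta$. Now (10) and (A4) give
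$$\|(\zeta+A)^{-1}b\|_{(1)}^2\le\frac C\delta\int_{\mathbb T}\frac1{\zeta+d^2}\le C\zeta^{-1/2}.$$
Applying $(\zeta+A)e^{-sA}$, which has norm at most $C/s$, proves the second bound. ∎

Define
$$K=-A+\delta B,\qquad Z(t)=\iota_b^*e^{tK}\iota_b,\qquad z(t)=\langle b,e^{-tA}b\rangle .$$

**Lemma 5.** Let $t>0$, $\sigma\ge0$ and $2c_0t\le\eta\le1-\sigma$. Then
$$\|Z(t)\|_{\sigma+\eta\to\sigma}\le Ct^{-3/2},\qquad\|Z(t)-z(t)\|_{\sigma+\eta\to\sigma}\le C\eta^{-1}t^{-1/2}.$$
Between the same spaces, $e^{tK}$, $e^{tK}\iota_b$ and $\iota_b^*e^{tK}$ are bounded uniformly in $\delta$.

*Proof.* Since $B$ commutes with $M$, we have $\|\delta B\|_{\sigma+\eta\to\sigma}\le c_0/(e\eta)$. Splitting the loss $\eta$ equally, $q$ factors $\delta B$ cost at most
$$(c_0q/e\eta)^q\le q!\,(c_0/\eta)^q.$$

For fixed $\delta$, $A$ is bounded on the weighted spaces by some $C_\delta$. So the expansion of $\sum t^nK^n/n!$ into words is dominated by $e^{C_\delta t}\sum_q(c_0t/\eta)^q<\infty$. It therefore represents $e^{tK}$, and can be regrouped into the Dyson series
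$$e^{tK}=\sum_{q\ge0}\int_{s_0+\dots+s_q=t}e^{-s_0A}\,\delta B\,e^{-s_1A}\cdots\delta B\,e^{-s_qA}\,ds.\tag{11}$$

The operators $\iota_f$ and $\iota_f^*$ have weighted norms at most $\|f\|_{(1)}$. By Lemma 4 and Dirichlet's integral, the term of order $q\ge1$ in $Z(t)$ has norm at most
$$Cq!\Big(\frac{c_0}\eta\Big)^q\int(s_0s_q)^{-3/4}ds=Cq!\Big(\frac{c_0}\eta\Big)^q\frac{\Gamma(1/4)^2\,t^{q-3/2}}{\Gamma(q-1/2)}\le Cq^{3/2}\,t^{-3/2}\Big(\frac{c_0t}\eta\Big)^q .$$
The term $q=0$ is $z(t)=\|e^{-tA/2}b\|^2\le Ct^{-3/2}$. Summing proves both bounds. The last assertion is the same calculation with fewer singular factors. ∎

### 4.3 The limit

**Proposition 6.** The function $z(t)$ converges for every $t>0$. If $t_i>0$ and $\sum t_i\le t_0$, then
$$\langle\Omega,Z(t_1)\cdots Z(t_n)\Omega\rangle\to\sum_{\varphi:\{1,\dots,n\}\to\{1,\dots,m\}}\ \prod_{j=1}^m\mathfrak m_{\kappa_j}\big((t_i)_{\varphi(i)=j}\big).\tag{12}$$
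Here $\mathfrak m_\kappa(\emptyset)=1$, and the functions $\mathfrak m_\kappa$ depend only on $\alpha,p,\kappa$. Both sides are bounded by $C^n\prod t_i^{-3/2}$.

*Proof.* The bound follows from Lemma 5 with $\eta_i=2c_0t_i$, since $\|\Omega\|_{(\sigma)}=1$.

*Step 1: rescaling near $\theta_j$.* For $F(\xi)=\int\hat F(u)e^{iu\xi}du$ in $L^2(\mathbb R,d\xi/2\pi)$, put
$$I_jF(\theta)=\delta^{-1/2}\sum_{n\in\mathbb Z}e^{in(\theta-\theta_j)}\int_{n\delta}^{(n+1)\delta}\hat F(u)\,du .$$
The map $I_j$ is a contraction and intertwines the projections onto nonnegative frequencies. Moreover,
$$I_jF-\delta^{-1/2}F\big((\cdot-\theta_j)/\delta\big)\to0\quad\text{in }L^2(\theta_j-\pi,\theta_j+\pi).\tag{13}$$
Indeed, for $\hat F\in C_c$, the function $\delta^{1/2}I_jF(\theta_j+\delta\xi)$ converges locally uniformly to $F$, and its norm over one period is at most $\|F\|$. The general case follows by density. In particular,
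$$\langle I_jF,I_{j'}F'\rangle\to\mathbf 1_{j=j'}\langle F,F'\rangle.$$

Let $\mathfrak h$ be the Hardy space of the upper half-plane. For uniformly bounded operators $X$ on $\ell^2$, write $X\approx_jX'$ if $XI_j-I_jX'\to0$ strongly on $\mathfrak h$. This relation is preserved by sums and products.

Let $\chi_j\in\mathfrak h$ be the outer function with $|\chi_j|^2=(1+\kappa_j\xi^{2p})^{-1}$ and $\chi_j(i)>0$. By (A2), (A3) and dominated convergence in the Poisson formula, $|\psi_1(\theta_j+\delta\xi)|\to|\chi_j(\xi)|$ for $\operatorname{Im}\xi\ge0$.

These functions are bounded by $1$. By Montel's theorem there are unimodular numbers $\gamma_j=\gamma_j(\delta)$ such that $\bar\gamma_j\psi_1(\theta_j+\delta\xi)\to\chi_j(\xi)$ in the open half-plane. The boundary values then converge weak-\*. Their moduli also converge, so they converge in $L^2_{\rm loc}(\mathbb R)$.

By (13), $\bar\gamma_jT_{\psi_1}\approx_jT_{\chi_j}$ and $\gamma_jT^*_{\psi_1}\approx_jT^*_{\chi_j}$. So (10) gives
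$$(1+A)^{-1}\approx_jT_{\chi_j}T_{\chi_j}^*,\qquad(1+A)^{-1}b=\sum_j\gamma_jI_j\chi_j+o(1).\tag{14}$$
The second statement uses $\mathsf k(\theta_j+\delta\xi)\to1$ and the tail bound $\delta^{-1}\int_{d>R}|\psi_1\mathsf k|^2\le C/R$, which follows from (A4).

For $s>0$, both $e^{-sA}$ and $(1+A)e^{-sA}$ are continuous functions on $[0,1]$ applied to $(1+A)^{-1}$. By Weierstrass approximation, the analogues of (14) hold for $e^{-sA}$ and $e^{-sA}b$. The limit objects at $\theta_j$ depend only on $s,p,\kappa_j$. In particular, $z(t)$ converges.

*Step 2: chains.* Fix $R$. Let $S_u$ be multiplication by $e^{iu\xi}$ on $\mathfrak h$. We have the exact identities
$$S^kI_j=e^{ik\theta_j}I_jS_{k\delta},\qquad S^{*k}I_j=e^{-ik\theta_j}I_jS_{k\delta}^* .$$
Also, $\min(\delta D,R)$ corresponds under $\approx_j$ to the Fourier multiplier $\min(u,R)$.

Let each $U_l$ be $S^{k_l}$ or $S^{*k_l}$ with $k_l\le R/\delta$, or else $\min(\delta D,R)$. For fixed positive times $s_l$, Step 1 gives
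$$\big\langle e^{-s_0A}b,\;U_1e^{-s_1A}\cdots U_q\,e^{-s_qA}b\big\rangle=\sum_{j=1}^me^{i\theta_j\sum\pm k_l}\,c_{\kappa_j}(\delta\mathbf k)+o(1).\tag{15}$$
The sign is $+$ for $S^k$ and $-$ for $S^{*k}$. The phases $\gamma_j$ have cancelled. The function $c_\kappa$ is the corresponding matrix element in $\mathfrak h$, and it is continuous.

The error in (15) is uniform in $\mathbf k$. Indeed, $S_u$ and $S_u^*$ are strongly continuous, so all the vectors in $\mathfrak h$ that occur lie in a compact set.

*Step 3: Wick's formula.* Insert (11) into each $Z(t_i)$. The estimates in Lemma 5 allow dominated convergence. So we may fix the order and the positive times in each factor. It suffices to show that the resulting integrand has a limit of the factorized form (12).

Let $B_R$ be obtained from $B$ by keeping only $k\le R/\delta$ and replacing $D$ by $\min(D,R/\delta)$. It commutes with $M$, obeys the same bound as $B$, and equals $B$ where $\delta M\le R$. Hence
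$$\|\delta(B-B_R)\|_{\sigma+\eta\to\sigma}\le2c_0\sup_{y>R}ye^{-\eta y}.$$
So replacing $B$ by $B_R$ changes the integrand by $o(1)$ as $R\to\infty$, uniformly in $\delta$.

Expand each $B_R$ and apply Wick's formula. Each $\mathsf a_k$ is paired with an $\mathsf a_k^*$ to its right, and each pair carries a sum $\sum_{k\le R/\delta}\alpha\delta^2k$. There are finitely many choices of letter types and pairings. For each choice, the summand is a product of $n$ chains (15).

Expanding this product assigns a label $\varphi(i)\in\{1,\dots,m\}$ to the $i$th chain. A pair joining chains $i$ and $i'$ carries the phase $e^{ik(\theta_{\varphi(i)}-\theta_{\varphi(i')})}$. Apart from these phases, we have Riemann sums of continuous functions, with measure $\alpha u\,du$ on $[0,R]$ for each pair.

If some pair joins different labels, the sum tends to zero. To see this, approximate the continuous function by step functions and sum the geometric series. The remaining pairings join only equal labels. Their sum converges, and the limit factors over the labels. The $j$th factor depends on the family only through $\kappa_j$.

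Finally, that factor is itself the limit of the truncated integrand for the one-point admissible family $a=\kappa_j\delta^{-2p}(2-2\cos\theta)^p$. By the uniform approximation above, it converges as $R\to\infty$. This proves (12). ∎

## 5. Proof of Theorem 2

### 5.1 Convergence of the transition measure

**Lemma 7.** Let $\rho_\delta$ be random measures on $\mathbb R$. Suppose that, for all $n$ and all $t_i>0$ with $\sum t_i\le t_0$,
$$\mathbb E\prod_{i=1}^n\int e^{t_iy}\rho_\delta(dy)\to\mathfrak m(t_1,\dots,t_n)\le C^n\prod t_i^{-3/2}.$$
Then $\rho_\delta$ converges in law for the vague topology, and the limit law depends only on $\mathfrak m$.

*Proof.* The Laplace transforms of the measures $\mathbb E\rho_\delta^{\otimes n}$ converge on an open set. So these measures converge vaguely, to limits determined by $\mathfrak m$.

Hence for $0\le f\in C_c$, all moments of $\int f\,d\rho_\delta$ converge. Taking $t_i=t_0/n$ bounds the $n$th limiting moment by $C_f^nn^{3n/2}$. This satisfies Carleman's condition for nonnegative random variables. So $\int f\,d\rho_\delta$ converges in law for every such $f$, which implies the lemma [Kal, Chapter 4]. ∎

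Let $v$ satisfy (H) and put $\delta=|\varepsilon_2|^{1/(2p+1)}$. By Lemma 1(i),
$$d_{TV}(\mathbb P_v,\mathbb P_{v_\delta})^2\le\alpha^{-1}\sum_{k>1/\delta}k^{4p+1}|V_k|^2\to0 .$$
So we work under $\mathbb P_{v_\delta}$, with the main example of §4.1. Then $K=\delta^{-2p}(\mathcal L_{v_\delta}-E_\delta)$.

Use the coordinate $y=(c-E_\delta)/\delta^{2p}$. Let $y_i$ be the particles in this coordinate, $\tau$ the transition measure, and $G$ its Stieltjes transform. Formulas (1) and (2) hold with $|\varepsilon_2|$ replaced by $\delta$. Put
$$\rho=\frac{\tau}{\delta g_1},\qquad Y(t)=\int e^{ty}\rho(dy).$$
By Lemma 1, $\widehat{Y(t)}=Z(t)$. By Lemma 5, for $t\le t_0$,
$$\mathbb E\,Y(t)\le Ct^{-3/2},\qquad\|Y(t)-z(t)\|_{L^2(\mathbb P)}\le Ct^{-1/2}.\tag{16}$$

By Proposition 6 and Lemma 7, $\rho$ converges in law to a random measure $\rho_\infty$. For $m=1$ its law depends only on $\alpha,p,\kappa_1$; denote this limit by $\rho^{\kappa_1}$.

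A sum of independent measures $\rho$, built from symbols with a single maximum each, has the limiting moments (12). Applying Lemma 7 to this sum shows that, for general $m$, $\rho_\infty$ has the law of an independent sum $\sum_j\rho^{\kappa_j}$.

### 5.2 From the transition measure to the rows

**The particles have the same limit.** Fix $\zeta$ with $\operatorname{Im}\zeta>0$. For real $y$,
$$\Big|\frac1{\zeta-y}-\int_0^{t_0}e^{t(y-1)}dt\Big|\le C\Big(\frac1{1+y^2}+e^{t_0y}\Big),\qquad\frac1{1+y^2}\le C\int_0^{t_0}te^{ty}dt .$$
By (16), $\int(1+y^2)^{-1}d\rho$ therefore has bounded mean, and
$$\frac{G(\zeta)}{\delta g_1}=\int_0^{t_0}e^{-t}Y(t)\,dt+O_P(1)=\int_0^\infty e^{-t}z(t)\,dt+O_P(1).$$
By (10), the last integral is $\langle b,(1+A)^{-1}b\rangle=1/\delta$. Thus $G(\zeta)/g_1=1+O_P(\delta)$.

Let $\nu=\delta^{-1}\sum_i\mathbf 1_{[y_i-\delta,y_i]}\,dy$. By (2),
$$\int\mathsf P_\zeta\,d\nu=-\frac1\delta\arg\frac{G(\zeta)}{g_1}=-\frac1\delta\operatorname{Im}\frac{G(\zeta)}{g_1}+O_P(\delta)=\int\mathsf P_\zeta\,d\rho+O_P(\delta).$$
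Taking $\zeta=i$ shows that $\int(1+y^2)^{-1}d\nu$ is tight. By uniqueness of Poisson integrals, the functions $(1+y^2)\mathsf P_\zeta(y)$ span a dense subspace of $C(\mathbb R\cup\{\infty\})$. Hence $\int f\,d(\nu-\rho)\to0$ in probability for every $f\in C_c$.

Write $\boldsymbol\delta_y$ for a unit point mass. The measure $\nu$ is obtained from $\sum_i\boldsymbol\delta_{y_i}$ by moving mass a distance at most $\delta$. Therefore
$$\sum_i\boldsymbol\delta_{y_i}\Rightarrow\rho_\infty.\tag{17}$$
In particular, $\rho_\infty$ is a point process.

**No particle escapes to $+\infty$.** By (1), $G(y)=(1+\frac\delta{y-y_1})H(y)$, where $H$ is positive and decreasing on $(y_2,\infty)$. The mean of $\tau$ is $-E_\delta\delta^{-2p}$. Using Jensen's inequality,
$$\tau(\{y_1\})=\delta H(y_1)\ge\frac\delta2\,G(y_1+\delta)\ge\frac{\delta}{2(y_1+\delta+E_\delta\delta^{-2p})}.$$
By (9), $g_1\le C\delta^{2p}$. So $\rho(\{y_1\})\ge c/(1+y_1)$ when $y_1\ge0$. Markov's inequality for $Y(t_0)$ now gives, for large $R$,
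$$\mathbb P(y_1>R)\le C(1+R)e^{-t_0R}.$$

**The limit has infinitely many points.** Let $z_\infty=\lim z$. By (10), for $\zeta\ge1$,
$$\int_0^\infty te^{-\zeta t}z(t)\,dt=\|(\zeta+A)^{-1}b\|^2=\frac{g_\zeta}{\delta g_1}\int_{\mathbb T}\frac1{\zeta+a}.$$
For fixed $\zeta$, (A4) gives $0\le\log(g_1/g_\zeta)\le(\zeta-1)\int_{\mathbb T}(1+a)^{-1}=O(\delta)$. So (9) and dominated convergence give
$$\int_0^\infty te^{-\zeta t}z_\infty(t)\,dt\ge c/\zeta .$$
A bound $z_\infty(t)=O(t^{-1/2})$ near zero would make this integral $O(\zeta^{-3/2})$. Hence $t^{1/2}z_\infty(t)\to\infty$ along some sequence $t\to0$.

For $t\le t_0/2$,
$$\int_{|y|>R}e^{ty}d\rho\le e^{-Rt/2}\big(Y(t/2)+Y(3t/2)\big).$$
So $Y(t)\Rightarrow\int e^{ty}d\rho_\infty$, and (16) passes to the limit by Fatou's lemma. Along the sequence above, $\int e^{ty}d\rho_\infty\to\infty$ in probability. This integral is at most $\rho_\infty(\mathbb R)+\int e^{t_0y/2}d\rho_\infty$. Hence $\rho_\infty(\mathbb R)=\infty$ almost surely.

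**Conclusion.** These two facts and (17) show that $(y_i)$ converges in finite-dimensional distributions to the ordered points of $\rho_\infty$. By (9), $y_i$ differs from $(\varepsilon_1\lambda_i-E)/\delta^{2p}$ by $o(1)$.

Define $\mathcal A^{\beta,p}$ to be the ordered points of $\rho^1$. Multiplying $v,\varepsilon_1,\varepsilon_2$ by $\kappa$ leaves $\mathbb P_v$ unchanged and multiplies the rescaled rows by $\kappa^{1/(2p+1)}$. So the points of $\rho^\kappa$ have the law of $\kappa^{1/(2p+1)}\mathcal A^{\beta,p}$. It remains to identify $\mathcal A^{\beta,1}$.

### 5.3 Identification with Airy$_\beta$

We use [RRV, Theorem 1.4]. For any $\beta>0$, let $w_1>\dots>w_N>0$ have density proportional to
$$\prod_{i<j}(w_i-w_j)^\beta\prod_iw_i^{\beta/2-1}e^{-\beta w_i/2}.\tag{18}$$
Then, as $N\to\infty$, the points $\tilde w_i=(w_i-4N)/(2^{4/3}N^{1/3})$ converge in finite-dimensional distributions to Airy$_\beta$.

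We construct an admissible family that degenerates to (18). For $\beta=2$, this degeneration is the Meixner-to-Laguerre limit used in [J].

**The reference measure.** Take $p=1$ and the specialization $p_k=Nr^k$. Choose $\delta$ and $\Lambda$ by
$$|\varepsilon_2|=\delta^3=\frac{(1-r)^3}{Nr(1+r)},\qquad\Lambda=\frac{(1-r)^2}{r\delta^2}=\delta N\frac{1+r}{1-r}.$$
The symbol is $v=\delta^3N(\pi_r-1)$. In the coordinate $y=(c-\max v)/\delta^2$,
$$y_i=\delta\Big(\alpha\lambda_i-i+1-\frac{2Nr}{1-r}\Big).$$
The partition has at most $N$ rows, so $y_{N+1}=-\Lambda$.

Put $\vartheta=\beta/2$ and $l_i=\lambda_i+\vartheta(N-i)$. The norm and principal specialization formulas [Mac, VI (10.16), (10.20)] give
$$\mathbb P_v(\lambda)\propto\prod_{i<j}\frac{\Gamma(l_i-l_j+1)\Gamma(l_i-l_j+\vartheta)}{\Gamma(l_i-l_j)\Gamma(l_i-l_j+1-\vartheta)}\ \prod_i\frac{\Gamma(l_i+\vartheta)}{\Gamma(l_i+1)}\,r^{2l_i}.$$
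The gamma ratios are asymptotic to $(l_i-l_j)^\beta$ and $(l_i+1)^{\vartheta-1}$, and are bounded by constant multiples of these.

Fix $N$ and let $r\to1$. By dominated convergence, $(\alpha(1-r^2)\lambda_i)_{i\le N}$ converges in law to (18). Also $\delta/(1-r)\to(2N)^{-1/3}$ and $\Lambda\to(2N)^{2/3}$. Hence $(y_i)_{i\le N}\Rightarrow(\tilde w_i)_{i\le N}$.

We remove the atom at $-\Lambda$ by reweighting the transition measure $\tau$. Taking residues in (1),
$$\rho':=\frac{r\Lambda}\delta\Big(1+\frac y\Lambda\Big)^2\tau=\sum_{i\le N}r\Big(1+\frac{y_i}\Lambda\Big)\prod_{j\le N,\ j\ne i}\Big(1+\frac\delta{y_i-y_j}\Big)\boldsymbol\delta_{y_i}.$$
As $r\to1$, this converges in law to $\sum_i(1+(2N)^{-2/3}\tilde w_i)\boldsymbol\delta_{\tilde w_i}$. As $N\to\infty$, the latter converges vaguely in law to the Airy$_\beta$ point process. By a diagonal argument, choose $r=r_N\to1$ so that $\rho'$ converges to Airy$_\beta$. Along this sequence, $\delta/(1-r)\to0$ and $\Lambda\to\infty$.

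**Admissibility.** Put $q=\delta^{-2}(2-2\cos\theta)$, so that $q\asymp d^2$ with $\theta_1=0$. Then
$$|\mathsf k|^2=\frac\Lambda{\Lambda+q},\qquad a:=\frac{\max v-v}{\delta^2}=\Lambda(1-|\mathsf k|^2)=\frac{\Lambda q}{\Lambda+q}.$$
We check the four conditions.

- (A1): For $|y|\le\delta$ we have $|q(\theta+iy)-q(\theta)|\le C(1+\sqrt q)$. For large $\Lambda$ this gives $|a(\theta+iy)-a(\theta)|\le C(1+\sqrt q)\Lambda^2/(\Lambda+q)^2\le C(1+\sqrt a)$.
- (A2) follows from $1+a\asymp\min(1+d^2,\Lambda)$.
- (A3) holds with $\kappa_1=1$.
- (A4) follows from $|\mathsf k|^2/(\zeta+a)\le1/(\zeta+q)$.

**Comparison of Laplace transforms.** Since $a=\delta^{-2}|(1-e^{i\theta})\mathsf k|^2$ is the squared modulus of an outer function,
$$\exp\int_{\mathbb T}\pi_r\log a=\frac{r\Lambda}{(1+r)^2}.$$
Moreover,
$$\int_{\mathbb T}\pi_r\log\Big(1+\frac1a\Big)\le\frac1\Lambda+\frac2{1-r}\int_{\mathbb T}\log\Big(1+\frac1q\Big)\le\frac1\Lambda+\frac{C\delta}{1-r}\to0 .$$
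So $g_1^{-1}\sim r\Lambda/(1+r)^2$. Also $(1-A/\Lambda)e_0=T_{\mathsf k}^*\mathsf k=\mathsf k/(1+r)$. Therefore
$$\mathcal I:=\Big(\frac{r\Lambda}\delta\Big)^{1/2}\Big(1+\frac K\Lambda\Big)\iota=(1+o(1))\,\iota_b+\mathcal E,\qquad\mathcal E=\Big(\frac{r\delta}\Lambda\Big)^{1/2}B\iota,$$
where $1+o(1)$ is a scalar.

The operator $\mathcal E$ preserves degree. By (4), its norm in degree $n$ is at most $C(\delta n/\Lambda)^{1/2}$. So $\mathcal E$ and $\mathcal E^*$ tend to zero in $\|\cdot\|_{\sigma+\eta\to\sigma}$ for each fixed $\eta>0$.

By Lemma 1, the variable $\int e^{ty}d\rho'$ is represented by $\mathcal I^*e^{tK}\mathcal I$. By Lemma 5, this operator differs from $Z(t)$ by $o(1)$ in $\|\cdot\|_{\sigma+4c_0t\to\sigma}$, for $\sigma+4c_0t\le1$.

So for $\sum t_i\le t_0$, the mixed moments of the Laplace transforms of $\rho'$ converge to $\mathfrak m_1$. By Lemma 7, $\rho'\Rightarrow\rho^1$. We chose the sequence so that $\rho'$ converges to Airy$_\beta$. Hence $\mathcal A^{\beta,1}$ is the Airy$_\beta$ process, and Theorem 2 is proved. ∎
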